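\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\calH}{\mathcal H}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[Harmonic measure on rotation domains]{Rectifiability of harmonic measure on Siegel disks and Herman rings}
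\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F50; Secondary 28A75, 30C85}
\keywords{Harmonic measure, rectifiable measures, Siegel disks, Herman rings, Schwarzian derivative}

\begin{document}

\begin{abstract}
Harmonic measure on the boundary of a simply connected attracting basin is singular to length unless that boundary is analytic. We establish the corresponding dichotomy for rotation domains. On each boundary component of a Siegel disk or Herman ring of a rational map, either harmonic measure is singular to length, or the whole component is a rectifiable, asymptotically smooth Jordan curve. Nothing is assumed about the rotation number or the topology of the boundary. The first alternative holds whenever the component contains a critical point, and whenever the rotation number is Diophantine. The same results hold for bounded Siegel disks of entire functions with finitely many singular values. Along the way, we prove a normality criterion for such maps in regions where they are close to the identity.
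\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The relation between harmonic measure and length records how much of the boundary of a plane domain looks flat from the inside. We describe this relation in the following terms. Here $\calH^1$ is one-dimensional Hausdorff measure on the Riemann sphere.

\begin{definition}
A finite Borel measure $\omega$ is
\begin{enumerate}
\item singular to length, written $\omega\perp\calH^1$, if it is concentrated on a set of zero $\calH^1$ measure;
\item purely unrectifiable if it gives zero mass to every rectifiable curve.
\end{enumerate}
\end{definition}

We will use three classical facts. Proofs can be found in \cite[Chapters VI and X]{GM05}.

\begin{theorem}\label{thm:classical}
Let $\psi$ map the unit disk conformally onto a domain $\Omega$ with harmonic measure $\omega$.
\begin{enumerate}
\item (F. and M. Riesz) If $\calH^1(\partial\Omega)<\infty$, then $\omega\ll\calH^1$.
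\item (Makarov \cite{Mak85}, Pommerenke \cite{Pom86}) After a null set is removed, the set of points where $\psi'$ has no finite nonzero angular limit is mapped by $\psi$ to a set of zero length.
\item (Bishop and Jones \cite{BJ90}) The restriction of $\omega$ to any rectifiable curve is absolutely continuous with respect to $\calH^1$.
\end{enumerate}
\end{theorem}

For a general domain, absolute continuity of $\omega$ says little about the boundary as a whole, which may have positive area and need not be locally connected. Domains that come from dynamics can be much more rigid.

\begin{theorem}[Przytycki, Urba\'nski and Zdunik \cite{PUZ89}, Zdunik \cite{Zdu91}]\label{thm:Zdunik}
Let $\Omega$ be a simply connected immediate basin of an attracting fixed point of a rational map. Then either $\omega\perp\calH^1$, or $\partial\Omega$ is an analytic Jordan curve or arc.
\end{theorem}

The proof of Theorem \ref{thm:Zdunik} uses the fact that the Riemann map conjugates the dynamics to an expanding map of the circle. In a Siegel disk or a Herman ring the dynamics is instead an irrational rotation, and there is no expansion or mixing. This leaves the following question.

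\begin{problem}\label{problem}
Suppose that the harmonic measure of a Siegel disk or Herman ring is not singular to length. Must the boundary be a rectifiable curve? Can it contain a critical point? Can the rotation number be Diophantine?
\end{problem}

The exceptional case really occurs. Avila, Buff and Ch\'eritat \cite{ABC04} found quadratic Siegel disks with $C^\infty$ boundary, and Buff and Ch\'eritat \cite{BC07} found examples of every finite order of smoothness. In the other direction, Graczyk and Jones \cite{GJ02} proved that the boundary of a quadratic Siegel disk has dimension greater than one if it is a quasicircle through the critical point. This covers rotation numbers of bounded type, and it is the earlier result closest to ours.

Much other work concerns the topology of the boundary. Siegel disks are known to be Jordan domains for rational maps and rotation numbers of bounded type \cite{Zha11}, and for quadratic polynomials with typical \cite{PZ04} or high type \cite{SY16} rotation numbers. The recent preprint \cite{JB26} treats all fixed quadratic Siegel disks. For results on the presence of critical points on the boundary, see \cite{Ghy84}, \cite{Her85}, \cite{GS03} and \cite{CR11}. We will not assume that the boundary is a curve.

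\subsection{Preliminaries}
In this paper we answer the three questions in Problem \ref{problem}.

\begin{definition}[Finite type]
A map $f$ has finite type if it is a rational map of degree at least two, or a transcendental entire function with finitely many singular values. We write $\Sing(f)$ for its set of critical and asymptotic values, and
\[P_T(f):=\bigcup_{0\le k<T}f^k(\Sing(f)),\qquad T=1,2,\dots.\]
\end{definition}

For $k\le T$, the iterate $f^k$ has finite type and is a covering over the complement of $P_T(f)$. By a \emph{rotation domain} we mean a periodic Siegel disk or Herman ring. When $f$ is transcendental, we require it to be bounded.

\begin{definition}[Asymptotically smooth curve]
A rectifiable Jordan curve is asymptotically smooth if the length of the shorter arc between two of its points $a,b$ is $(1+o(1))|a-b|$, uniformly as $|a-b|\to0$.
\end{definition}

\begin{mainthm}[Characterization of rectifiable boundaries]\label{thm:A}
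Let $\Delta$ be a rotation domain of a map of finite type. Let $\Gamma$ be a component of $\partial\Delta$, and let $\omega$ be the restriction to $\Gamma$ of the harmonic measure of $\Delta$. The following are equivalent.
\begin{enumerate}
\item $\omega$ is not singular to length.
\item $\omega$ gives positive mass to some rectifiable curve.
\item $\calH^1(\Gamma)<\infty$.
\item $\Gamma$ is an asymptotically smooth Jordan curve, and $\omega$ has the same null sets as arc length on $\Gamma$.
\end{enumerate}
\end{mainthm}

An irrational number $\alpha$ is a \emph{Herman number} if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to a rotation. All Diophantine numbers have this property; see \cite{Yoc02}.

\begin{mainthm}[Singularity of harmonic measure]\label{thm:B}
In the setting of Theorem \ref{thm:A}, suppose that $\Gamma$ contains a critical point of the first return map of $\Delta$, or that the rotation number of $\Delta$ is a Herman number. Then $\omega$ is singular to length and purely unrectifiable, and $\calH^1(\Gamma)=\infty$.
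\end{mainthm}

We do not give an arithmetic criterion that decides between the two alternatives in the remaining cases.

Let $q_n$ be the denominators of the convergents of the rotation number. If $\omega$ is not singular, then $\Delta$ is nearly flat at most places at the scale $1/q_n$. There are about $q_n$ such places, and $f^{q_n}$ has only $O(q_n)$ singular values. So some flat place has few singular values near it, and we can pull the flatness back to every other place.

This argument misses the scales between $1/q_{n+1}$ and $1/q_n$, and there may be arbitrarily many of them. At those scales the geometry is governed by the displacement $f^{q_n}-\id$, which is very small and is controlled only inside $\Delta$. The next theorem carries that control across the boundary. We write $\D_R=\{|z|<R\}$.

\begin{mainthm}[Normality near the identity]\label{thm:C}
Let $R>0$, let $N$ be a positive integer, and let $F_n$ be maps of finite type such that
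\begin{enumerate}
\item[(F1)] $F_n\to\id$ locally uniformly on $\D_R$;
\item[(F2)] $\#(P_T(F_n)\cap\D_R)\le NT$ for all $n$ and $T$;
\item[(F3)] if $F_n$ is rational, the forward orbit of $\infty$ under $F_n$ misses $\D_R$.
\end{enumerate}
Let $c_n\in\C$. If the functions $c_n(F_n-\id)$ are uniformly bounded near $0$, then on each compact subset of $\D_R$ they are uniformly bounded for large $n$.
\end{mainthm}

There is no bound on the degrees of the maps in Theorem \ref{thm:C}.

We now fix notation for the proofs of Theorems \ref{thm:A} and \ref{thm:B}. Replace $f$ by the first return map, so that $f(\Delta)=\Delta$. If $f$ is rational, conjugate it so that $\infty\in\Delta$, and let $O$ be the closure of the orbit of $\infty$. This is a compact subset of $\Delta$. If $f$ is transcendental, set $O=\emptyset$. In both cases $\Gamma$ is a compact subset of $\C$.

For some $0<h\le1/4$ there is a bounded holomorphic map
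\[\varphi:\{0<\im z<2h\}\to\Delta\]
which is $1$-periodic, is injective modulo $\Z$, tends to $\Gamma$ as $\im z\to0$, and satisfies
\begin{equation}\label{eq:conj}
f(\varphi(z))=\varphi(z+\alpha).
\end{equation}
Up to sign, $\alpha$ is the rotation number. The measure $\omega$ has the same null sets as the image of Lebesgue measure on $\R/\Z$ under the boundary values of $\varphi$. We write $z=x+iy$ and
\[\ell:=\log\varphi',\qquad S\varphi:=\ell''-\tfrac12(\ell')^2.\]
By Koebe's theorem there is a constant $C_0$ with
\begin{equation}\label{eq:koebe}
y|\ell'(z)|+y^2|\ell''(z)|\le C_0\qquad(0<y\le h).
\end{equation}

Let $p_n/q_n$ be the convergents of $\alpha$, and put $\theta_n=q_n(q_n\alpha-p_n)$. Then $0<|\theta_n|<q_n/q_{n+1}$ and $q_{n+2}\ge2q_n$. Any $q_n$ consecutive points of an orbit $x+j\alpha$ are $1/(2q_n)$-separated in $\R/\Z$, and every point of $\R/\Z$ lies within $2/q_n$ of one of them. The letter $C$ denotes constants that do not depend on $n$.

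\subsection{Outline}
In Sections \ref{sec:return}--\ref{sec:length} we assume that $\omega$ is not singular to length. Section \ref{sec:return} proves uniform flatness at the scales $1/q_n$, and Section \ref{sec:between} uses Theorem \ref{thm:C} to reach all other scales. In Section \ref{sec:length} we show that the errors are square summable. Theorems \ref{thm:A} and \ref{thm:B} follow in Section \ref{sec:proofs}. Section \ref{sec:identity}, which is independent of the others, proves Theorem \ref{thm:C}. Three auxiliary lemmas are proved in the appendix.

\section{Flatness at the scales of closest return}\label{sec:return}

Here we show that $\Delta$ is nearly flat at every place at the scale $1/q_n$. We abbreviate $q=q_n$ and $\theta=\theta_n$. All limits are taken as $n\to\infty$. They are locally uniform in the complex variable and uniform in the indices.

For $x\in\R/\Z$, define an affine chart and a rescaled copy of $\varphi$ by
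\[L_x(\zeta)=\varphi\Big(x+\frac iq\Big)+\frac1q\,\varphi'\Big(x+\frac iq\Big)\zeta,
\qquad g_x(w)=L_x^{-1}\circ\varphi\Big(x+\frac{i+w}q\Big).\]
Then $g_x(0)=0$ and $g_x'(0)=1$. The maps $g_x$ are univalent on rectangles that exhaust $\{\im w>-1\}$. By Koebe's theorem $|L_x'|\le4\dist(L_x(0),\Gamma)\to0$, uniformly in $x$. In particular, for fixed $R$ and large $n$ the disks $L_x(\D_R)$ miss $O$.

\begin{lemma}\label{lem:good}
The function $\varphi'$ has a finite nonzero angular limit almost everywhere. There are a set $E\subset\R/\Z$ with $|E|\ge7/8$ and a constant $A$ such that, for $x\in E$ and large $n$,
\[A^{-1}\le q|L_x'|\le A,\qquad\text{and}\qquad g_x\to\id\ \text{ on }\{\im w>-1\}.\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:classical}(2) to restrictions of $\varphi$ to rectangles. Since $\omega$ is not singular, the set $E_0$ where $\varphi'$ has a finite nonzero angular limit has positive measure. By \eqref{eq:conj},
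\begin{equation}\label{eq:cocycle}
\varphi'(z+\alpha)=f'(\varphi(z))\,\varphi'(z).
\end{equation}
There are finitely many critical points on $\Gamma$, and each is the angular limit of $\varphi$ only on a null set. Hence $E_0+\alpha\subset E_0$ up to a null set, and ergodicity gives $|E_0|=1$.

By Egorov's theorem, we can choose $E$ so that $\varphi'(x+iy)$ converges uniformly on $E$ as $y\to0$, with limits bounded away from $0$ and $\infty$. Then $g_x'(it)\to1$ for each $t>-1$, uniformly in $x\in E$. Normality and the identity theorem give $g_x\to\id$.
\end{proof}

By averaging over $x$, choose for each $n$ a point $x$ such that $x_j:=x+j\alpha$ lies in $E$ for all but at most $q/2$ indices $0\le j<4q$. Call $j$ \emph{good} if $x_j\in E$, and write $L_j=L_{x_j}$ and $g_j=g_{x_j}$. Each of the four \emph{blocks} $[0,q),\dots,[3q,4q)$ contains at least $q/2$ good indices.

\begin{lemma}\label{lem:count}
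Let $R\ge1$, and let $m$ points be given, with repetitions allowed. Then each block contains a good index $j$ such that at most $CR^2m/q$ of the points lie in $L_j(\D_R)$. The constant $C$ depends only on $A$.
\end{lemma}

\begin{proof}
Within a block, the disks of radius $1/(4q)$ about the points $x_j+i/q$ are disjoint modulo $\Z$. By the Koebe one-quarter theorem, the disks $L_j(\D_{1/16})$ are also disjoint. For good $j$ their radii are comparable to $1/q$. Comparing areas, we see that a point belongs to $L_j(\D_R)$ for at most $(32A^2R)^2$ good indices in the block. Now average over these indices.
\end{proof}

For $j\le k$, set
\[H_{j,k}:=L_k^{-1}\circ f^{k-j}\circ L_j.\]
By \eqref{eq:conj}, $H_{j,k}\circ g_j=g_k$. In particular $H_{j,k}(0)=0$ and $H_{j,k}'(0)=1$. The next lemma is a version of the bounded degree pull-back argument of Ma\~n\'e \cite{Man93} and of Carleson, Jones and Yoccoz \cite{CJY94}. It is proved in the appendix.

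\begin{lemma}\label{lem:pullback}
Fix $R\ge1$ and an integer $D\ge1$, and let $n$ be large. Let $0\le j\le k<4q$, and suppose that $f^t(v)\in L_k(\D_{4R})$ for at most $D$ pairs $(v,t)$ with $v\in\Sing(f)$ and $0\le t<4q$. Then the component $V$ of $H_{j,k}^{-1}(\D_{2R})$ containing $0$ is a simply connected domain in $\C$, and $H_{j,k}:V\to\D_{2R}$ is proper, with degree bounded in terms of $f$, $\Gamma$ and $D$.
\end{lemma}

We can now prove the main result of this section. Let
\[F_j:=L_j^{-1}\circ f^q\circ L_j,\qquad\text{so that}\qquad F_j(g_j(w))=g_j(w+\theta).\]

\begin{theorem}\label{thm:return}
The following hold for all $q\le j<2q$, whether or not $j$ is good.
\begin{enumerate}
\item $g_j\to\id$ on $\{\im w>-1\}$.
\item $F_j-\id-\theta\to0$ on $\C$.
\item For each $R\ge1$ there is $N$ such that $\#(P_T(F_j)\cap\D_R)\le NT$ for all large $n$ and all $T\ge1$.
\end{enumerate}
\end{theorem}

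\begin{proof}
For each $n$, fix a good index $j_0$ in the first block. Let $R\ge1$. Apply Lemma \ref{lem:count} to the points $f^t(v)$ with $v\in\Sing(f)$ and $0\le t<4q$. This gives a good index $j_1$ in the last block that satisfies the hypothesis of Lemma \ref{lem:pullback}, with $D$ independent of $n$. Put $H=H_{j_0,j_1}$, and let $V$ be the domain given by that lemma.

We claim that $H\to\id$ on $\D_{2R}$. Both $g_{j_0}$ and $g_{j_1}$ tend to the identity, so $H\to\id$ on a fixed neighborhood of $0$. In particular, $V$ contains a fixed disk about $0$. Let $\psi:\D_1\to V$ be a Riemann map with $\psi(0)=0$. Then
\[H\circ\psi=2R\,b,\]
where $b$ is a Blaschke product of bounded degree with $b(0)=0$. The number $|\psi'(0)|=2R|b'(0)|$ is at most $2R$, and it is bounded below because $V$ contains a fixed disk.

Along a subsequence, $\psi$ therefore tends to a univalent map $\psi_\infty$, and $b$ tends to a finite Blaschke product $b_\infty$. We have $\psi_\infty=2Rb_\infty$ near $0$, and hence on $\D_1$. So $b_\infty$ is injective and must be a rotation. It follows that $H=2R\,b\circ\psi^{-1}\to\id$ on $\D_{2R}$ along the subsequence. Every subsequence has a further subsequence of this kind, and the claim follows.

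For $j_0\le k\le3q$ we have $H=H_{k,j_1}\circ H_{j_0,k}$. Thus $H_{j_0,k}$ is injective on $\D_R$ for large $n$. It has no pole there, since $L_{j_1}(\D_{2R})$ misses $O$. As $R$ is arbitrary, Koebe's distortion theorem gives $H_{j_0,k}\to\id$ on $\C$. Consequently
\begin{equation}\label{eq:H}
H_{j,k}\to\id\ \text{ on }\C,\qquad j_0\le j\le k\le3q.
\end{equation}

Statement (1) now follows from $g_j=H_{j_0,j}\circ g_{j_0}$. For (2), note that $x_{j+q}=x_j+\theta/q$ modulo $\Z$. Therefore
\[F_j=L_j^{-1}\circ L_{j+q}\circ H_{j,j+q}=g_j(\theta)+g_j'(\theta)\,H_{j,j+q},\]
and we apply (1) and \eqref{eq:H}.

To prove (3), fix $T$. By Lemma \ref{lem:count}, there is $k\in[2q,3q)$ such that $L_k(\D_{2R})$ contains at most $CR^2(T+2)$ points of $P_{q(T+2)}(f)$. By \eqref{eq:H}, $f^{k-j}$ maps $L_j(\D_R)$ injectively into $L_k(\D_{2R})$ once $n$ is large, independently of $k$ and $T$. It also maps $P_{qT}(f)$ into $P_{q(T+2)}(f)$. Since $L_j(P_T(F_j))\subset P_{qT}(f)$, this proves (3).
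\end{proof}

\section{Flatness at intermediate scales}\label{sec:between}

When $\theta$ is small, the error in Theorem \ref{thm:return}(2) could a priori be much larger than $\theta$ itself. We first rule this out.

\begin{lemma}\label{lem:relative}
For $q\le j<2q$, we have $(F_j-\id)/\theta\to1$ on $\C$.
\end{lemma}

\begin{proof}
It suffices to consider a choice of indices $j=j(n)$, and a subsequence along which $|\theta|$ is either bounded below or tends to zero. In the first case the lemma is Theorem \ref{thm:return}(2).

In the second case, Theorem \ref{thm:return} shows that the maps $F_j$ satisfy (F1) and (F2) on every disk $\D_R$, for large $n$. Condition (F3) holds because $L_j(\D_R)$ misses $O$. Moreover,
\[\frac{F_j(g_j(w))-g_j(w)}\theta=\frac{g_j(w+\theta)-g_j(w)}\theta\to1,\]
so $(F_j-\id)/\theta\to1$ near $0$. By Theorem \ref{thm:C} these functions are locally uniformly bounded on $\C$, and Vitali's theorem completes the proof.
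\end{proof}

We measure flatness at height $y$ by
\[\eta(y):=\sup_x\,y\,|\ell'(x+iy)|.\]

\begin{theorem}\label{thm:flat}
There are numbers $\epsilon_n\to0$ such that, for large $n$,
\begin{equation}\label{eq:profile}
\eta(y)\le\epsilon_nq_ny+\frac{C_0}{q_{n+1}y},\qquad\frac1{2q_{n+1}}\le y\le\frac2{q_n}.
\end{equation}
Furthermore, $\eta(y)\to0$ as $y\to0$.
\end{theorem}

\begin{proof}
Fix $q\le j<2q$. Let $\lambda=\log g_j'$, with $\lambda(0)=0$. Write $v=1+\im w$ and $\sigma=q_n/q_{n+1}$, and consider points $w$ with $|\re w|\le2$ and $\sigma/2\le v\le2$. As $j$ varies, the corresponding points $x_j+(i+w)/q$ cover the strip in \eqref{eq:profile}. We have $v=qy$ and $y|\ell'|=v|\lambda'|$. So it is enough to show that
\begin{equation}\label{eq:lambda}
|\lambda'(w)|\le\epsilon_n+C_0\sigma/v^2.
\end{equation}

For $1\le v\le2$, this follows from Theorem \ref{thm:return}(1). Put $R_0=4+e^{1+2C_0}$. By Lemma \ref{lem:relative}, we may choose $\epsilon_n\to0$ so that the principal logarithm satisfies
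\[|\log F_j'|\le\epsilon_n|\theta|\quad\text{on }\D_{R_0}.\]
Now move $w$ vertically downward from the line $v=1$. As long as $g_j(w)$ remains in $\D_{R_0}$, we have
\[\lambda(w+\theta)-\lambda(w)=\log F_j'(g_j(w)).\]
Indeed, the two sides differ by a continuous function with values in $2\pi i\Z$, and both are small when $v=1$. By \eqref{eq:koebe}, $|\lambda''|\le C_0/v^2$ on the horizontal segment from $w$ to $w+\theta$. Since $|\theta|<\sigma$, Taylor's formula gives \eqref{eq:lambda} on this part of the vertical line.

Integrating \eqref{eq:lambda}, we get $|\lambda|\le1+2C_0$ there, provided $v\ge\sigma/2$. A second integration gives $|g_j(w)|\le3+e^{1+2C_0}<R_0$. Hence $g_j(w)$ cannot leave $\D_{R_0}$ while $v\ge\sigma/2$, and \eqref{eq:profile} follows.

For the last statement, fix $M>1$. On $[M/q_{n+1},1/q_n]$, estimate \eqref{eq:profile} gives $\eta\le\epsilon_n+C_0/M$. On $[1/q_{n+1},M/q_{n+1}]$, the function $\eta$ tends to zero uniformly, by Theorem \ref{thm:return}(1) with $n+1$ in place of $n$. Let $n\to\infty$ and then $M\to\infty$.
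\end{proof}

\begin{corollary}\label{cor:jordan}
The map $\varphi$ extends continuously to $\R$ and induces a homeomorphism from $\R/\Z$ onto $\Gamma$. The curve $\Gamma$ contains no critical point of $f$.
\end{corollary}

\begin{proof}
Since $\eta(y)\le1/4$ for small $y$, we have
\begin{equation}\label{eq:holder}
C^{-1}y^{1/4}\le|\varphi'(x+iy)|\le Cy^{-1/4}\qquad(0<y\le h).
\end{equation}
So $\varphi$ extends continuously, with $\varphi(\R)=\Gamma$ and $|\varphi(x+iy)-\varphi(x)|\le Cy^{3/4}$.

Suppose that $\varphi(a)=\varphi(b)$ for some $a,b\in\R$. Then $\varphi(a+j\alpha)=\varphi(b+j\alpha)$ for all $j\ge0$. Hence $\varphi(z+b-a)=\varphi(z)$ on $\R$, and by the reflection principle on the whole strip. This forces $b-a\in\Z$.

Finally, \eqref{eq:cocycle} and \eqref{eq:holder} give $|f'(\varphi(x+iy))|\ge C^{-1}y^{1/2}$. If $\varphi(x)$ were a critical point, the left side would be $O(y^{3/4})$, which is impossible.
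\end{proof}

\section{Finiteness of length}\label{sec:length}

A curve can be asymptotically flat and still have infinite length. To prove that $\Gamma$ is rectifiable, we estimate a square function of the Schwarzian derivative. The connection between this square function and length is due to Astala and Zinsmeister \cite{AZ91} and to Bishop and Jones \cite{BJ94}. For large $n$, define
\[a_n(x):=\int_{1/q_{n+1}}^{1/q_n}|S\varphi(x+iy)|^2y^3\,dy,\qquad e_n:=\int_0^1a_n(x)\,dx.\]
The second part of the next lemma comes from summing the Schwarzian derivative of $f$ along an orbit. Graczyk and \'Swi\k{a}tek used this idea in \cite{GS03}.

\begin{lemma}\label{lem:layers}
The functions $a_n$ have the following properties.
\begin{enumerate}
\item $\sup_xa_n(x)\to0$.
\item $a_n(x)\le2a_n(x+j\alpha)+C/q_n$ for all $x$ and all $0\le j<q_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_n=\sup\{\eta(y):y\le2/q_n\}$, and let $1/q_{n+1}\le y\le1/q_n$. Apply Cauchy's estimate to $\ell'$ on the disk of radius $y/2$ about $z$. Together with \eqref{eq:koebe} and \eqref{eq:profile}, this gives
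\[y^2|S\varphi(z)|\le C\min\Big\{\eta_n,\ q_ny+\frac1{q_{n+1}y}\Big\}.\]
Therefore
\[a_n(x)\le C\eta_n\int_{1/q_{n+1}}^{1/q_n}\Big(q_ny+\frac1{q_{n+1}y}\Big)\frac{dy}y\le2C\eta_n,\]
which proves (1).

By Corollary \ref{cor:jordan}, the Schwarzian derivative $Sf$ is bounded near $\Gamma$. The chain rule applied to \eqref{eq:conj} gives
\[S\varphi(z+\alpha)-S\varphi(z)=Sf(\varphi(z))\,\varphi'(z)^2.\]
By \eqref{eq:holder}, the right side is $O(y^{-1/2})$. For $j<q_n$ and $y\le1/q_n$, it follows that
\[y^3|S\varphi(z+j\alpha)-S\varphi(z)|^2\le Cq_n^2y^2\le C.\]
Integrating in $y$ proves (2).
\end{proof}

We also need a standard consequence of the existence of angular derivatives. Its proof is in the appendix.

\begin{lemma}\label{lem:sawtooth}
There are a compact set $K\subset\R/\Z$ with $|K|>0$ and a number $y_1>0$ such that
\[\iint_{\dist(x,K)\le y\le y_1}|S\varphi(x+iy)|^2y^3\,dx\,dy<\infty.\]
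\end{lemma}

\begin{theorem}\label{thm:carleson}
We have $\sum_ne_n<\infty$, and
\begin{equation}\label{eq:carleson}
\lim_{t\to0}\ \sup_{|I|=t}\ \frac1t\int_I\int_0^t|S\varphi(x+iy)|^2y^3\,dy\,dx=0,
\end{equation}
where $I$ ranges over intervals.
\end{theorem}

\begin{proof}
Let $K_n=\{x:\dist(x,K)\le2/q_n\}$. We first check that
\begin{equation}\label{eq:Kn}
\sum_n\int_{K_n}a_n<\infty.
\end{equation}
The pairs $(x,n)$ with $\dist(x,K)\le1/q_{n+1}$ contribute a finite amount, by Lemma \ref{lem:sawtooth}. For each $x$, at most three values of $n$ satisfy $1/q_{n+1}<\dist(x,K)\le2/q_n$. By Lemma \ref{lem:layers}(1), these pairs also contribute a finite amount.

For any $x$, consider the points $x+j\alpha$, $0\le j<q_n$, that belong to $K_n$. The closed intervals of radius $2/q_n$ about them cover $K$, so there are at least $|K|q_n/4$ such points. Summing Lemma \ref{lem:layers}(2) over them gives
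\[\frac{|K|}4\,a_n(x)\le\frac2{q_n}\sum_{j=0}^{q_n-1}(\chi_{K_n}a_n)(x+j\alpha)+\frac C{q_n}.\]
Integrate in $x$ and sum over $n$. By \eqref{eq:Kn}, and since $\sum1/q_n<\infty$, we obtain $\sum e_n<\infty$.

Now let $1/q_{n+1}<|I|=t\le1/q_n$, and let $m>n$. Each point of $\R/\Z$ lies in at most $2q_mt+1\le3q_mt$ of the intervals $I+j\alpha$, $0\le j<q_m$. Averaging Lemma \ref{lem:layers}(2) over $j$, we get
\[\int_Ia_m\le\frac2{q_m}\sum_{j=0}^{q_m-1}\int_{I+j\alpha}a_m+\frac{Ct}{q_m}\le t\Big(6e_m+\frac C{q_m}\Big).\]
So the normalized integral in \eqref{eq:carleson} is at most
\[\sup_xa_n(x)+\sum_{m>n}\Big(6e_m+\frac C{q_m}\Big),\]
and this tends to zero.
\end{proof}

The passage from \eqref{eq:carleson} to the geometry of $\Gamma$ does not involve the dynamics. It follows known lines (see \cite{Pom78} and \cite{AZ91}), and we give the short argument in the appendix.

\begin{lemma}\label{lem:smooth}
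The function $\varphi$ is absolutely continuous on $\R$, with nonzero derivative almost everywhere, and $\Gamma$ is asymptotically smooth.
\end{lemma}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Corollary \ref{cor:jordan} and Lemma \ref{lem:smooth} show that (1) implies (4). Clearly (4) implies (2) and (3).

The set $\Gamma$ is a nondegenerate continuum. So the component $\Omega$ of its complement in the sphere that contains $\Delta$ is conformally a disk. By the maximum principle, the nonzero measure $\omega$ is dominated by the harmonic measure of $\Omega$. Theorem \ref{thm:classical}(3) now shows that (2) implies (1), and Theorem \ref{thm:classical}(1) shows that (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, it suffices to prove that $\omega\perp\calH^1$. Suppose not. By Corollary \ref{cor:jordan}, $\Gamma$ is a Jordan curve without critical points, so the hypothesis forces $\alpha$ to be a Herman number. We reach a contradiction by the argument of Ghys \cite{Ghy84}.

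The map $f$ is injective on $\Gamma$ and has no critical point there, so it is injective near $\Gamma$. It preserves the side of $\Gamma$ that contains $\Delta$, and hence also the other side. Conjugate $f$ by a Riemann map of the other side. By reflection, we obtain an analytic circle diffeomorphism with rotation number $\pm\alpha$. This diffeomorphism is analytically conjugate to a rotation, so it preserves arbitrarily thin annuli around the circle. Therefore $f$ preserves a bounded open neighborhood of $\Gamma$. By Montel's theorem, this contradicts the fact that $\Gamma$ lies in the Julia set.
\end{proof}

\section{Maps close to the identity}\label{sec:identity}

In this section we prove Theorem \ref{thm:C}. We compare a map close to the identity with the flow of a vector field, as is customary in the study of parabolic bifurcations; see for example \cite{BC12}. The vector field is produced by a rescaling in the manner of Zalcman \cite{Zal75}. Each of its trajectories that arrives from infinity in finite time must carry singular values, and (F2) limits the number of such trajectories.

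We need the following result. The transcendental case is Langley's theorem, applied to $-Z$. The polynomial case is classical: near infinity, the time coordinate $\int_\infty^\zeta du/Z(u)$ has local degree $d-1$.

\begin{theorem}[See \cite{Lan17}]\label{thm:langley}
Let $Z$ be entire, and consider the trajectories of $\dot\zeta=Z(\zeta)$ that tend to infinity in finite negative time. If $Z$ is a polynomial of degree $d\ge2$, there are $d-1$ pairwise disjoint such trajectories. If $Z$ is transcendental, there are infinitely many.
\end{theorem}

Let $F_n$ be as in Theorem \ref{thm:C}. Set
\[X_n=F_n-\id,\qquad M_n(z,r)=\max_{|u-z|\le r}|X_n(u)|,\qquad m=2N+2,\qquad\Lambda=2^{m+1}.\]
The function $X_n$ is not identically zero, since $F_n$ has finite type.

\begin{lemma}\label{lem:order}
Every zero of $X_n$ in $\D_R$ has order at most $N+1$.
\end{lemma}

\begin{proof}
A zero of order $d\ge2$ is a parabolic fixed point of $F_n$ with $d-1$ invariant immediate basins. By Fatou's theorem, each of these basins contains a singular value; see \cite{Ber93}. The orbits of these values are infinite and pairwise disjoint, and they converge to the fixed point. So for some $T_0$ and all $T$, condition (F2) gives $NT\ge(d-1)(T-T_0)$. Let $T\to\infty$.
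\end{proof}

\begin{lemma}[Doubling of the displacement]\label{lem:doubling}
For each $R'<R$ there is $r_0>0$ such that, for all large $n$,
\[M_n(z,2r)\le\Lambda M_n(z,r)\qquad\text{whenever }|z|\le R'\text{ and }0<r\le r_0.\]
\end{lemma}

\begin{proof}
Fix $R'<R''<R$, and let $r_1=(R-R'')/4$. For large $n$ and $|z|\le R''$, define
\[\rho_n(z):=\sup\{r\in[0,r_1]:M_n(z,2t)\le\Lambda M_n(z,t)\text{ for all }0<t\le r\}.\]
For fixed $n$, the function $\rho_n$ is bounded away from zero. To see this, let $z\to z_*$ and $t\to0$, and let $d\le m$ be the order of vanishing of $X_n$ at $z_*$. Then
\[\frac{M_n(z,2t)}{M_n(z,t)}=(1+o(1))\Big(\frac{|z-z_*|+2t}{|z-z_*|+t}\Big)^d\le(1+o(1))\,2^m,\]
and the assertion follows by compactness.

\emph{Rescaling.} Suppose that the lemma is false. Then, along a subsequence, $\rho_n(w_n)\to0$ for some points $|w_n|\le R'$. Start at $z=w_n$. Whenever there is a point $z'$ with $|z'-z|\le\rho_n(z)^{1/2}$ and $\rho_n(z')<\rho_n(z)/2$, move to $z'$. The total distance traveled is at most $4\rho_n(w_n)^{1/2}$, and the process stops because $\rho_n$ is bounded below. We arrive at a point $z_n$ such that $s_n:=\rho_n(z_n)\to0$ and
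\[\rho_n(z)\ge s_n/2\quad\text{for }|z-z_n|\le s_n^{1/2}.\]
By continuity, $M_n(z_n,2s_n)=\Lambda M_n(z_n,s_n)$. Covering a disk by smaller disks, we also get
\[M_n(z_n,t+s_n/2)\le\Lambda M_n(z_n,t),\qquad s_n/2\le t\le s_n^{1/2}.\]
Hence, along a further subsequence, the functions
\[Z_n(\zeta):=\frac{X_n(z_n+s_n\zeta)}{M_n(z_n,s_n)}\]
converge locally uniformly to an entire function $Z$. Its maximum modulus is $1$ on $|\zeta|=1$ and $2^{m+1}$ on $|\zeta|=2$. So $Z$ is not a polynomial of degree at most $m$.

Put $\mu_n=M_n(z_n,s_n)/s_n$. By the mean value inequality and (F1),
\[(\Lambda-1)\mu_n\le\max_{|z-z_n|\le2s_n}|X_n'(z)|\to0.\]
In the coordinate $\zeta$, the map $F_n$ becomes $G_n=\id+\mu_nZ_n$. By the convergence of Euler's method, $G_n^{\lfloor t/\mu_n\rfloor}$ tends to the time $t$ flow of $Z$, locally uniformly in $(\zeta,t)$ wherever that flow is defined. In the same way, the iterates of the branch of $G_n^{-1}$ close to the identity tend to the backward flow.

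\emph{Locating singular values.} By Theorem \ref{thm:langley}, there are $\tau>0$ and pairwise disjoint trajectories
\[\gamma_1,\dots,\gamma_m:(0,3\tau)\to\C\]
of $Z$ such that $\gamma_i(t)\to\infty$ as $t\to0$. They are not periodic, so they are injective. Let $T_n=\lceil\tau/\mu_n\rceil$. We claim that every disk $B$ centered at $\gamma_i(\tau)$ meets $P_{T_n}(G_n)$ for all large $n$.

Suppose that $B$ misses $P_{T_n}(G_n)$ for infinitely many $n$, and write $\gamma=\gamma_i$. Choose $0<\epsilon<\tau$ with $\gamma([\tau,\tau+2\epsilon])\subset B$. Fix $0<t<\tau$, and let $k=\lfloor t/\mu_n\rfloor$. For large $n$, the $k$-th iterate of the local inverse of $G_n$ is defined on a connected neighborhood of this arc in $B$. Since $G_n^k$ is a covering over $B$, this iterate extends to an injective map on $B$. By (F3), the extension has no pole. Apply Koebe's distortion theorem to it, and let $n\to\infty$. We obtain
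\[|\gamma(\tau-t)-\gamma(\tau+\epsilon-t)|\le C\,|\gamma(\tau+\epsilon-t)-\gamma(\tau+2\epsilon-t)|,\]
where $C$ depends only on $B$ and the three points $\gamma(\tau)$, $\gamma(\tau+\epsilon)$, $\gamma(\tau+2\epsilon)$. As $t\to\tau$, the left side tends to infinity while the right side stays bounded. This proves the claim.

\emph{Counting.} By the claim, there are points $v_{n,i}\in P_{T_n}(G_n)$ with $v_{n,i}\to\gamma_i(\tau)$. The points
\[G_n^k(v_{n,i}),\qquad0\le k<T_n,\quad1\le i\le m,\]
belong to $P_{2T_n}(G_n)$, and they lie within $o(1)$ of the disjoint compact arcs $\gamma_i([\tau,2\tau])$. For fixed $i$ and large $n$ they are distinct, because a primitive of $1/Z$ near the arc changes by $\mu_n(1+o(1))$ at each step. In the original coordinate, all of these points lie in $\D_R$. Thus (F2) gives $mT_n\le2NT_n$, contrary to the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
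Fix $R'<R$, and let $r_0$ be given by Lemma \ref{lem:doubling}. Choose $0<r\le\min\{r_0,R'\}$ so that $|c_n|M_n(0,r)$ is bounded. For large $n$ and $r\le t\le R'$,
\[M_n(0,t+r)\le\max_{|z|\le t-r}M_n(z,2r)\le\Lambda M_n(0,t).\]
Iterating, we get $|c_n|M_n(0,R')\le\Lambda^{\lceil R'/r\rceil}|c_n|M_n(0,r)$.
\end{proof}

\appendix
\section{}

We prove here the three lemmas that were postponed. The notation is that of Sections \ref{sec:return}--\ref{sec:length}.

\begin{proof}[Proof of Lemma \ref{lem:pullback}]
Cover $\Gamma$ by finitely many charts in which $f$ is a power map. This gives $\delta>0$ and $d\ge1$ with the following property. If $p$ is close enough to $\Gamma$, and $U\ni f(p)$ is a simply connected domain with $\diam U<\delta$, then the component of $f^{-1}(U)$ containing $p$ is simply connected and maps properly onto $U$ with degree at most $d$.

For $0\le t\le k-j$ and $r\le4R$, let $V_t(r)$ be the component of $f^{-t}(L_k(\D_r))$ containing $L_{k-t}(0)$. It lies in $\C$, since $L_k(\D_{4R})$ misses $O$. By the maximum principle, if $V_t(r)$ is simply connected, then so is $V_t(r')$ for $r'<r$. Call $t\ge1$ \emph{singular} if $V_{t-1}(4R)$ meets $\Sing(f)$. By hypothesis, there are at most $D$ singular times.

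Put $r_i=2^{-i/D}\cdot4R$. We prove the following by induction on $t$: if $i$ is the number of singular times in $[1,t]$, then $V_t(r_i)$ is simply connected, and $f^t$ maps it properly onto $L_k(\D_{r_i})$ with degree at most $d^i$. This is clear for $t=0$. If $t+1$ is not singular, then $f:V_{t+1}(r_i)\to V_t(r_i)$ is a covering, and hence a conformal isomorphism.

Suppose that $t+1$ is singular. Let $\psi:\D_1\to L_{k-t}^{-1}(V_t(r_i))$ be a Riemann map with $\psi(0)=0$. Then $H_{k-t,k}\circ\psi=r_ib$, where $b$ is a Blaschke product of degree at most $d^D$ with $b(0)=0$. In particular $|\psi'(0)|\le4R$. The set $\{|b|<2^{-1/D}\}$ is covered by at most $d^D$ hyperbolic disks centered at the zeros of $b$, with radii bounded in terms of $d$ and $D$. So its component containing $0$ has bounded hyperbolic diameter. Koebe's theorem now gives
\[\diam V_t(r_{i+1})\le C(d,D,R)\,|L_{k-t}'|,\]
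which is less than $\delta$ for large $n$. The choice of $\delta$ and $d$ completes the induction. Since $r_i\ge2R$ for $i\le D$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sawtooth}]
By Lemma \ref{lem:good}, $\ell$ has a finite angular limit almost everywhere. By the theorem of Marcinkiewicz and Zygmund \cite[Chapter X]{GM05}, it follows that $|\ell'|^2$ is integrable over the cone $\{u+iy:|u-x|<5y,\ y<h\}$ for almost every $x$. Cauchy's estimate and \eqref{eq:koebe} give
\[y^2|S\varphi(z)|^2\le\frac C{y^2}\iint_{|z'-z|<y/2}|\ell'(z')|^2.\]
Therefore
\[J(x):=\iint_{|u-x|<2y,\ y<h/2}|S\varphi(u+iy)|^2y^2\,du\,dy\]
is finite almost everywhere. Choose a set $K'$ of positive measure on which $J$ is bounded. By the Lebesgue density theorem and Egorov's theorem, there are a compact set $K\subset K'$ of positive measure and $0<y_1<h/2$ such that
\[|K'\cap(x-y,x+y)|\ge y\qquad\text{for }x\in K\text{ and }y\le y_1.\]
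By Fubini's theorem, the integral in the lemma is at most $\int_{K'}J<\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Let $t$ be so small that $\eta\le1$ on $(0,t]$. Integrate by parts along a vertical line. For $0<s<t$, this gives
\[\int_s^t|\ell'|^2y\,dy\le\frac{\eta(t)^2}2+\int_s^t|\ell'||\ell''|y^2\,dy,\]
and hence
\[\int_s^t|\ell'|^2y\,dy\le\eta(t)^2+\int_s^t|\ell''|^2y^3\,dy.\]
We also have $|\ell''|^2y^3\le2|S\varphi|^2y^3+\frac12|\ell'|^2y$. Absorb the last term and let $s\to0$, to obtain
\[\int_0^t|\ell'|^2y\,dy\le2\eta(t)^2+4\int_0^t|S\varphi|^2y^3\,dy.\]
By Theorems \ref{thm:flat} and \ref{thm:carleson}, $|\ell'|^2y\,dx\,dy$ is a vanishing Carleson measure.

Since $\ell'$ is periodic, its Fourier expansion gives a decomposition $\ell(z)=b(e^{2\pi iz})+b_0(z)$, where $b$ is holomorphic on $\D_1$ and $b_0$ is holomorphic across $\R$. The Carleson measure characterization of VMOA shows that $b\in\mathrm{VMOA}$; see \cite[Chapter VI]{Gar07}. By the John--Nirenberg inequality, $e^b$ belongs to the Hardy space $H^1$. So $\varphi$ is absolutely continuous on $\R$, with derivative $e^\ell\ne0$ almost everywhere.

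Let $\ell_I$ denote the mean of $\ell$ over an interval $I=[x,x']$. The John--Nirenberg inequality also gives
\[\frac1{|I|}\int_I|e^{\ell-\ell_I}-1|\to0\quad\text{uniformly as }|I|\to0.\]
Thus both the chord $|\varphi(x')-\varphi(x)|$ and the length of $\varphi(I)$ equal $(1+o(1))|I||e^{\ell_I}|$. Since $\varphi:\R/\Z\to\Gamma$ is a homeomorphism, $\Gamma$ is asymptotically smooth.
\end{proof}

\end{document}
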